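\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\Ci}{\mathbb{S}^1}
\newcommand{\BB}{\mathbb{B}(\rho,\beta,\sigma)}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\begin{center}
{\LARGE The rigidity dichotomy for circle homeomorphisms with several break points}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ and $g$ be piecewise $C^{2+\nu}$ circle homeomorphisms, conjugate by a homeomorphism $h$ which matches their break points and the logarithmic sizes $\sigma_1,\dots,\sigma_d$ of the breaks. Suppose that the mean nonlinearity $\Sigma=\sigma_1+\dots+\sigma_d$ is not zero. We determine for which sizes $h$ is typically smooth. If exactly one $\sigma_i$ has the sign of $\Sigma$, then for almost every rotation number $h$ is a $C^1$ diffeomorphism, whatever the number, magnitude and positions of the breaks. If at least two $\sigma_i$ have the sign of $\Sigma$, then rigidity fails for almost every rotation number and almost all positions, however small the breaks: there is a continuum of piecewise analytic maps with the same data and pairwise singular conjugacies.
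\end{abstract}

\section{Introduction}

By Denjoy's theorem, a $C^2$ diffeomorphism of the circle $\Ci=\mathbb{R}/\mathbb{Z}$ with irrational rotation number is topologically conjugate to a rotation. Herman \cite{He} and Yoccoz \cite{Yo} proved that the conjugacy is smooth when the diffeomorphism is smooth enough and the rotation number is Diophantine. The \emph{rigidity problem} asks for the same conclusion for maps with singular points. Here the singular points are \emph{breaks}, that is, jumps of the derivative. A smooth conjugacy must carry each break to a break of the same size, and conjugacies which fail to do so are singular in many cases \cite{AM,DMS}. The question is whether this necessary condition is sufficient for typical combinatorics.

For one break the answer is positive. Khanin and Vul \cite{KV} showed that the renormalizations approach a family of M\"obius pairs. The dynamics on this family was analysed by Khanin and Khmelev \cite{KhKh}, Khanin and Teplinsky \cite{KT}, and Khanin and Koci\'c \cite{KK14}. This work led to the theorem of Khanin, Koci\'c and Mazzeo \cite{KKM}: for almost every rotation number, two maps with one break of the same size are $C^1$-conjugate. One can replace neither ``almost every'' by ``every'' \cite{KK13}, nor $C^1$ by $C^{1+\varepsilon}$ \cite{Ko}. The theorem extends to several breaks on a single orbit \cite{KK16}.

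For breaks on different orbits, the renormalizations still approach piecewise M\"obius maps. This was proved by Cunha and Smania \cite{CS13}, by Begmatov, Cunha and Dzhalilov \cite{BCD} in low smoothness, and by Ghazouani and Khanin \cite{GK}, who also found an invariant symplectic form on the limiting family. When the mean nonlinearity vanishes, the limiting maps are piecewise affine. In that case rigidity was established by Cunha and Smania \cite{CS14} for bounded combinatorics and by Berk and Trujillo \cite{BT} for almost all combinatorics; see also \cite{BC}.

Much less is known when the mean nonlinearity is not zero. The closest result is that of Goncharuk, Gorbovickis and Yampolsky \cite{GGY}. By a perturbation argument they proved $C^{1+\varepsilon}$-rigidity under three assumptions: the rotation number has bounded type, the breaks stay uniformly separated under renormalization, and their sizes are sufficiently small. Teplinsky \cite{Te} studies the limiting family for several breaks. Mion-Mouton \cite{MM} proves a related rigidity theorem for de Sitter tori with one singular point. He points out that the monotonicity of the rotation number, which is used there, does not suffice for two or more points.

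In this paper we settle the rigidity problem for typical combinatorics and all break sizes with non-zero sum. The answer depends only on signs. If exactly one break has the sign of the sum, rigidity holds for almost every rotation number, without any smallness or separation assumption. In all other cases it fails almost everywhere. In particular, the theorem of \cite{KKM} is false for two breaks of the same sign.

The positive result rests on a quantity attached to a \emph{pair} of conjugate maps, which increases at each renormalization step up to an exponentially small error. It plays the role of the monotone quadratic forms of Lewowicz \cite{Le} and Wojtkowski \cite{Wo}, but it does not require the two maps to be close. Its monotonicity comes from convexity, which was already used for one break in \cite{KV}. For the negative result we obtain circle maps as fixed points of an operator on conformal measures, in the sense of Douady and Yoccoz \cite{DY}. At suitable large partial quotients the measure can concentrate in either of two places, and infinitely many such choices can be prescribed independently.

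\section{Renormalization and dynamical partitions}

Fix $\nu\in(0,1]$. Circle homeomorphisms are assumed to preserve orientation, and arcs are closed. A homeomorphism $f$ is \textbf{piecewise $C^{2+\nu}$} with break points $b_1,\dots,b_d$ if it is a $C^{2+\nu}$ diffeomorphism on each of the closed arcs into which these points cut the circle. The \textbf{size} of the break $b_i$ and the \textbf{nonlinearity} of $f$ are
$$
\sigma_i=\log\frac{Df(b_i-)}{Df(b_i+)},\qquad \NN f=D\log Df .
$$
The \textbf{mean nonlinearity} is $\int\NN f\,dx=\Sigma:=\sigma_1+\dots+\sigma_d$.

Let $f$ have irrational rotation number $\rho=[a_1,a_2,\dots]$ with convergents $p_n/q_n$. Put $\theta_n=|q_n\rho-p_n|$, so that $\theta_{n-1}=a_{n+1}\theta_n+\theta_{n+1}$. We use the following facts from \cite[Ch.~VI]{He}. The map $f$ is conjugate to the rotation $T(x)=x+\rho$, and $\log Df$ has zero mean for the invariant probability measure. For every function $\psi$ of bounded variation with zero mean for this measure, and with $V=\Var\log Df$,
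\begin{equation}\label{DK}
\Big|\sum_{j<q_n}\psi(f^jx)\Big|\le\Var\psi,\qquad e^{-V}\le Df^{q_n}\le e^{V}.
\end{equation}

Mark a point $x_0=0$ and put $x_j=f^j(0)$. We use Rauzy--Veech induction for two intervals, so the other break points play no part in the combinatorics. A \textbf{state} of the induction is a pair $(l,r)$ of return times with $x_l<0<x_r$. The first return map to $[x_l,x_r]$ is $f^r$ on $[x_l,0]$ and $f^l$ on $[0,x_r]$. The two towers
$$
\{f^j[x_l,0]:0\le j<r\},\qquad \{f^j[0,x_r]:0\le j<l\}
$$
form a partition $\xi(l,r)$ of the circle, whose elements we call \textbf{atoms}. The next state $(l',r')$ is obtained in one of two ways.
\begin{itemize}
\item \textbf{Right step}, if $x_{l+r}>0$. Put $(l',r')=(l,l+r)$, $I_0=[0,x_r]$, $N=l$.
\item \textbf{Left step}, if $x_{l+r}<0$. Put $(l',r')=(l+r,r)$, $I_0=[x_l,0]$, $N=r$.
\end{itemize}
For $0\le j\le N$, the point $x_{l+r+j}$ cuts $I_j=f^jI_0$ into a left piece $L_j$ and a right piece $R_j$. The partition $\xi(l',r')$ is obtained by making these cuts for $j<N$. For both types of step,
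\begin{equation}\label{top}
L_N=[x_{l'},x_{l'+r'}],\qquad R_N=[x_{l'+r'},x_{r'}].
\end{equation}

The \textbf{$n$-th dynamical partition} $\xi_n$ corresponds to $\{l,r\}=\{q_{n-1},q_n\}$. It has $q_n$ \textbf{long} atoms of invariant measure $\theta_{n-1}$ and $q_{n-1}$ \textbf{short} atoms of invariant measure $\theta_n$. The short atoms of $\xi_n$ are long atoms of $\xi_{n+1}$. The $a_{n+1}$ steps leading from $\xi_n$ to $\xi_{n+1}$ form \textbf{block $n$}. They all have the same type, and the types of the blocks alternate.

For a homeomorphism $F$ defined on an arc $J$, the \textbf{zoom} $Z_JF:[0,1]\to[0,1]$ is $F$ written in the increasing affine coordinates of $J$ and $F(J)$. Let $I^{(n)}$ be the arc $[x_l,x_r]$ of the partition $\xi_n$. The \textbf{renormalization} $\mathcal R^nf$ is the first return map to $I^{(n)}$, rescaled to $[0,1]$.

Below, $C>0$ and $\lambda\in(0,1)$ denote constants which do not depend on $n$ and may change from line to line.

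\begin{lemm}\label{geom}
\begin{itemize}
\item[(a)] Let the arcs $K$ and $K'$ meet. If $K$ has invariant measure $\theta_m$ and $K'$ has invariant measure at most $k\theta_m$, $k\in\mathbb N$, then $|K'|\le(2k+1)e^{kV}|K|$.
\item[(b)] Follow a nested sequence of atoms through blocks $n,n+1,n+2$. At some step, determined by the combinatorics alone, the current atom is cut and the piece which is kept is at most $C$ times as long as the other one.
\item[(c)] If $I\in\xi_n$ contains an atom $K$ which occurs in block $m\ge n$, then $|K|\le C\lambda^{m-n}|I|$. The long atoms of $\xi_n$ have total length at least $1/C$.
\end{itemize}
\end{lemm}
\begin{proof}
(a) The arcs $f^{iq_m}K$, $|i|\le k$, cover $K'$. Apply (\ref{DK}).

(b) By (a), it is enough to find a cut in which, for some $m$, the discarded piece has invariant measure at least $\theta_m$ and the kept piece at most $2\theta_m$. The current atom is long at the beginning of block $m$ for $m=n$ or $m=n+1$.

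Let $a_{m+1}\ge2$. Pieces of measure $\theta_m$ are cut off one at a time. Either such a piece is kept before the last step, or the last but one step keeps measure $\theta_m+\theta_{m+1}$ and discards $\theta_m$. Both cuts are suitable.

Let $a_{m+1}=1$. The two pieces have measures $\theta_m$ and $\theta_{m+1}$. The cut is suitable unless the first is kept and $a_{m+2}\ge2$. In that event the previous case applies to block $m+1$.

(c) The first assertion follows from (b). For the second, the $j$-th short atom and the $j$-th long atom meet at $x_j$, so (a) applies.
\end{proof}

\section{Main Results}

Let $\rho$ be irrational, let $\beta=(\beta_1,\dots,\beta_d)$ be distinct points of $\Ci$, and let $\sigma=(\sigma_1,\dots,\sigma_d)$ be non-zero real numbers. Denote by $\BB$ the set of piecewise $C^{2+\nu}$ homeomorphisms $f=H_f\circ T\circ H_f^{-1}$ whose break points are $b_i=H_f(\beta_i)$, with sizes $\sigma_i$. This set is never empty (see Section 4). For $f,g\in\BB$, the map $h=H_g\circ H_f^{-1}$ is called the \textbf{matching conjugacy}. It satisfies $h\circ f=g\circ h$ and sends each break to a break of the same size.

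\begin{defi}\label{D}
Put $\hat a_n=\sup_{m\ge1}a_m/(1+|m-n|)^2$. We write $\rho\in\mathcal D$ if, for some $A$, the set of $n$ with $\hat a_n\le A$ has positive lower density. These $n$ are called \textbf{good}.
\end{defi}

The set $\mathcal D$ contains all numbers of bounded type, and it has full Lebesgue measure. Indeed, in the natural extension of the Gauss map, $(a_m)_{m\in\mathbb Z}$ is an ergodic stationary sequence, and the event $a_m>t$ has probability $O(1/t)$. Hence for large $A$ the event that $a_m\le A(1+|m|)^2$ for all $m$ has positive probability, and Birkhoff's theorem applies. Note also that $a_n=O(n^2)$ for $\rho\in\mathcal D$.

\begin{theo}\label{main1}
Suppose that $\sigma_i\Sigma>0$ for exactly one index $i$. Let $\rho\in\mathcal D$, let $\beta$ be arbitrary, and let $f,g\in\BB$. Then the matching conjugacy $h$ is a $C^1$ diffeomorphism. With $b_i$ as the marked point, the conjugacies between $\mathcal R^nf$ and $\mathcal R^ng$ satisfy
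$$
\|Z_{I^{(n)}}h-\mathrm{Id}\|_{C^1}\le C\lambda^n .
$$
If $\rho$ has bounded type, then $h$ is $C^{1+\varepsilon}$ for some $\varepsilon>0$.
\end{theo}

\begin{theo}\label{main2}
Suppose that $\sigma_i\Sigma>0$ for at least two indices $i$. Let both sequences $(a_{2n})$ and $(a_{2n+1})$ be unbounded, as they are for almost every $\rho$. Then for almost every $\beta$ the class $\BB$ contains a continuum of piecewise analytic maps such that the matching conjugacy between any two of them is singular. Moreover, the matching conjugacy between any $f\in\BB$ and all but countably many of these maps is singular.
\end{theo}

Berk and Trujillo \cite{BT} proved that if $\Sigma=0$, then for almost every $(\rho,\beta)$ any two piecewise $C^3$ maps in $\BB$ are $C^1$-conjugate. Together with their theorem, our results cover all sizes.

\begin{cor}\label{main3}
Fix $\sigma$, and call $(\rho,\beta)$ rigid if any two piecewise $C^3$ maps in $\BB$ are conjugate by a $C^1$ diffeomorphism. If $\sigma_i\Sigma>0$ for at most one $i$, then almost every $(\rho,\beta)$ is rigid. Otherwise almost no $(\rho,\beta)$ is rigid. In particular, maps with two breaks are typically rigid if and only if $\sigma_1\sigma_2<0$.
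\end{cor}

\begin{rem}
For $d=1$, Theorem \ref{main1} gives a new proof of the theorem of \cite{KKM}. Theorem \ref{main2} shows that the combinatorial assumptions of \cite{GGY} cannot be replaced by a condition of full measure, even for arbitrarily small breaks.
\end{rem}

The paper is organized as follows. Section 4 treats conformal measures. In Section 5 we construct the monotone quantity, and in Section 6 we bound the distance between two maps by its increments. Section 7 describes how conformal measures concentrate at large partial quotients. The main theorems are proved in Section 8.

\section{Conformal measures}

Let $\psi$ have bounded variation and $\int\psi\,dx=0$. Write $S_k\psi=\sum_{j<k}\psi\circ T^j$. A probability measure $m$ is \textbf{$\psi$-conformal} if $m(TE)=\int_Ee^\psi dm$ for all Borel sets $E$.

Let $\mathcal P$ be the space of probability measures on $\Ci$ with the weak topology. For $m\in\mathcal P$, let $\psi_m$ be the right-continuous function of zero mean with
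$$
d\psi_m=\Sigma m-\sum_i\sigma_i\delta_{\beta_i}.
$$
The next lemma is a version of the theorem of Douady and Yoccoz \cite{DY}. We include a proof because our functions have jumps.

\begin{lemm}\label{conf}
There is exactly one $\psi$-conformal measure. It has full support and no point masses. The map $\Phi:\mathcal P\to\mathcal P$ which sends $m$ to the $\psi_m$-conformal measure is continuous.
\end{lemm}
\begin{proof}
Let $\psi_n$ have zero mean and variation at most $V$. Suppose that $m_n\to m$ in $\mathcal P$ and that $m_n\circ T-e^{\psi_n}m_n\to0$ in total variation. By (\ref{DK}), $m\circ T^{q_k}\ge e^{-V}m$ for every $k$, so $m$ has no point masses. Suppose also that $\psi_n(x_n)\to\psi(x)$ whenever $x_n\to x$ and $x$ lies outside some countable set. Then we may pass to the limit, and $m$ is $\psi$-conformal.

This shows first that conformal measures have no point masses. Their supports are invariant, hence full. Next take $\psi_n=\psi$ and
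$$
m_n=Z_n^{-1}\sum_{j<q_n}e^{S_j\psi(0)}\delta_{j\rho},
$$
where $Z_n$ is the normalizing factor. By (\ref{DK}), $Z_n\to\infty$ and $\|m_n\circ T-e^\psi m_n\|\le(1+e^V)/Z_n$. This proves existence. Once uniqueness is known, the first paragraph also gives the continuity of $\Phi$.

Let $m$ and $m'$ be $\psi$-conformal. The proof of Lemma \ref{geom} used only the second bound in (\ref{DK}), so the lemma holds for $T$ with lengths measured by $m$ or $m'$. The long atoms of $\xi_n$ are disjoint iterates of one arc. Hence the ratios $m(I)/m'(I)$ over these atoms agree up to a bounded factor. By Lemma \ref{geom}(c), they lie in $[1/C,C]$. Short atoms are long at the next level, so $m$ and $m'$ are equivalent. If $m\ne m'$, then the normalized positive and negative parts of $m-m'$ are conformal and mutually singular, which is impossible.
\end{proof}

Suppose that $m=\Phi(m)$, and put $H(x)=m[0,x]$ and $f=H\circ T\circ H^{-1}$. Then $\log Df=\psi_m\circ H^{-1}$. Thus $f$ has breaks of sizes $\sigma_i$ at the points $H(\beta_i)$, and $\NN f=\Sigma$ elsewhere. So \emph{every fixed point of $\Phi$ defines a piecewise analytic map in $\BB$}. A fixed point exists by the Schauder--Tychonoff theorem.

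The next lemma uses a duality argument in the spirit of \cite{DY,NT}.

\begin{lemm}\label{convex}
If $f\in\BB$ and $\Sigma>0$, then $f$ is $C^\infty$-conjugate to a map whose nonlinearity has a positive lower bound.
\end{lemm}
\begin{proof}
Every smooth $\chi$ with $\int\chi\,dx=0$ is the nonlinearity of a smooth circle diffeomorphism $k$, and
$$
\big(\NN(kfk^{-1})\circ k\big)\,Dk=\NN f+(\chi\circ f)Df-\chi .
$$
Regard the right side as a continuous function on the disjoint union of the closed arcs between the breaks. Suppose that no $\chi$ makes it strictly positive. The Hahn--Banach theorem gives a probability measure $m$ on this union such that $\int\NN f\,dm\le0$ and $\int((\chi\circ f)Df-\chi)\,dm=0$ for all such $\chi$.

After projection to the circle, this says that $f_*(Df\,m)=m+c\,dx$ for a constant $c$. A point mass of $m$ would propagate along a forward orbit, and by (\ref{DK}) the orbit would have infinite mass. So there are no point masses, and we may regard $m$ as a measure on the circle. Since $f_*(Df\,dx)=dx$, iteration gives $\int Df^{q_n}dm=1+cq_n$. Hence $c=0$. By the uniqueness in Lemma \ref{conf}, $m$ is Lebesgue measure. Then $\int\NN f\,dm=\Sigma>0$, a contradiction.
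\end{proof}

\section{A monotone quantity}

In Sections 5 and 6 we assume that $\rho\in\mathcal D$, that $f,g\in\BB$, and that
\begin{equation}\label{stand}
b_1=0,\qquad \sigma_i<0\ \text{ for } i\ge2,\qquad \inf\NN f>0,\qquad\inf\NN g>0 .
\end{equation}
No atom has $0$ in its interior. Therefore \emph{$f$ is convex on every atom $I$, and $g$ is convex on $hI$}. We consider only blocks $n\ge n_0$, with $n_0$ large. An atom is \textbf{singular} if it has a break in its interior, and \textbf{regular} otherwise. Each partition has at most $d$ singular atoms, and each of them contains one break.

The function
$$
\varphi=\tfrac12(\log Dg\circ h-\log Df)
$$
is continuous, because the jumps cancel. It has bounded variation and zero mean for the invariant measure. Put $y_j=\sum_{i<j}\varphi(x_i)$. For an arc $J=[a,b]=[x_i,x_j]$ define
$$
\|J\|=|J|+|hJ|,\qquad w(J)=\log\frac{|hJ|}{|J|},\qquad Y(J)=y_j-y_i,
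$$
$$
E(J)=w(fJ)-w(J)-\varphi(a)-\varphi(b),\qquad \dev(J)=\|Z_Jh-\mathrm{Id}\|_{C^0}.
$$
Then
\begin{equation}\label{dY}
Y(fJ)-Y(J)=\varphi(b)-\varphi(a)=O(\|J\|).
\end{equation}
We have $E(J)=e_g(hJ)-e_f(J)$, where
$$
e_f(J)=\log\frac{|fJ|}{|J|}-\frac12\big(\log Df(a+)+\log Df(b-)\big).
$$
If $J$ has no break in its interior, Taylor's formula gives
$$
\frac{\partial e_f}{\partial b}=\frac{Df(b)}{f(b)-f(a)}-\frac1{b-a}-\frac12\NN f(b)=O(|J|^\nu).
$$
Hence, if such an arc is cut into a left piece $L$ and a right piece $R$,
\begin{equation}\label{ereg}
e_f(J)=O(|J|^{1+\nu}),\qquad e_f(J)-e_f(L)=O(|R|\,|J|^\nu).
\end{equation}
If $J$ is a singular atom with the break $b_i$ in relative position $t$, then
$e_f(J)=\log(te^{\sigma_i/2}+(1-t)e^{-\sigma_i/2})+O(|J|)$. The same estimates hold for $g$. So for singular atoms
\begin{equation}\label{esing}
|E(J)|\le C(\dev(J)+\|J\|).
\end{equation}

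\textbf{One step.} Consider a step $(l,r)\to(l',r')$ of block $n$. For $0\le j\le N$ put
$$
\pi_j=e^{-\alpha_j}=\frac{|L_j|}{|I_j|},\qquad
\tilde\pi_j=e^{-\tilde\alpha_j}=\frac{|hL_j|}{|hI_j|},\qquad
\delta_j=\tilde\alpha_j-\alpha_j,
$$
$$
\kappa_j=\mathcal K(\alpha_j,\tilde\alpha_j),\qquad\text{where}\quad
\mathcal K(\alpha,\tilde\alpha)=\int_0^1\frac{dt}{e^{(1-t)\alpha+t\tilde\alpha}-1}.
$$
Thus $\kappa_j$ lies between $|L_j|/|R_j|$ and $|hL_j|/|hR_j|$. Since $1/(e^\alpha-1)$ is the derivative of $\log(1-e^{-\alpha})$, we have the exact relations
\begin{equation}\label{delta}
\delta_j=w(I_j)-w(L_j),\qquad \kappa_j\delta_j=w(R_j)-w(I_j).
\end{equation}
To the state $(l,r)$ we attach the numbers
$$
c=y_l+y_r-y_{l+r},\qquad
s=\begin{cases}\kappa_0&\text{if the step from $(l,r)$ is a right step,}\\ 0&\text{if it is a left step.}\end{cases}
$$
Primes will refer to the state $(l',r')$. We claim that
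\begin{equation}\label{mono}
\kappa_0\ge\kappa_1\ge\dots\ge\kappa_N\ge s' .
\end{equation}
Indeed, $\mathcal K$ decreases in both variables, while $\alpha_j$ and $\tilde\alpha_j$ increase with $j$ by convexity. If $s'\ne0$, it is computed from the cut of $[0,x_{r'}]$ at $x_{l'+r'}$. By (\ref{top}), this cut has the right piece $R_N$ and a left piece contained in $L_N$. This proves the last inequality.

Put $A_j=Y(L_j)$, $B_j=Y(R_j)$ and $X_j=B_j+y_{l'}$. Their values at the two ends of the tower are
\begin{equation}\label{ends}
\begin{array}{llll}
\text{right step:}&A_0=y_{l+r},&B_0=y_r-y_{l+r},&X_0=c,\\
\text{left step:}&A_0=y_{l+r}-y_l,&B_0=-y_{l+r},&X_0=0,\\
\text{both steps:}&A_N=y_{l'+r'}-y_{l'},&B_N=y_{r'}-y_{l'+r'},&X_N=c'.
\end{array}
\end{equation}
For $j<N$, put $z_j=X_j-\delta_j$ if $I_j$ is regular, and $z_j=X_j$ if it is singular.

Write $\Delta u_j=u_{j+1}-u_j$. Write $u_j\simeq v_j$ if $\sum_{j<N}|u_j-v_j|\le C\lambda^n$.

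\begin{lemm}\label{floor}
In every step of block $n$,
\begin{align}
\Delta(\kappa X)_j&\simeq\Delta A_j+z_j\Delta\kappa_j,\label{id1}\\
\Delta(\kappa X^2)_j&\simeq\kappa_j\delta_j\Delta B_j+(2X_j-\delta_j)\Delta A_j+z_j^2\Delta\kappa_j.\label{id2}
\end{align}
\end{lemm}
\begin{proof}
We begin with rough bounds. Every index $i$ of a point $x_i$ used in the step is at most $2q_{n+1}$. So it is a sum of at most $2+a_1+\dots+a_{n+1}=O(n^3)$ denominators, and $y_i=O(n^3)$ by (\ref{DK}). The arcs $L_j$ and $R_j$ have invariant measure at least $\theta_{n+1}$. By repeated use of Lemma \ref{geom}(a), they and their $h$-images have length at least $e^{-Cn^3}$. In view of (\ref{delta}), all of $A_j$, $B_j$, $X_j$, $\delta_j$, $\kappa_j\delta_j$ are $O(n^3)$.

Next, $\kappa_j\min(\alpha_j,\tilde\alpha_j)\le1$, and therefore $\kappa_j\max(\alpha_j,\tilde\alpha_j)\le1+|\kappa_j\delta_j|$. Also $|R_j|\le\alpha_j|I_j|\le\alpha_{j+1}|I_j|$, and likewise for $g$. Hence
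\begin{equation}\label{kR}
\kappa_{j+1}\|R_j\|\le Cn^3\|I_j\| .
\end{equation}
Finally, $\|I_j\|\le C\lambda^n$ and $\sum_{j<N}\|I_j\|\le2$. So we may neglect terms $O(n^C\|I_j\|^{1+\nu})$ on regular atoms and terms $O(n^C\|I_j\|)$ on singular ones.

Let $I_j$ be singular. By (\ref{dY}), the terms containing $\Delta A_j$ or $\Delta B_j$ are negligible. Since $\Delta X_j=O(\|R_j\|)$, (\ref{kR}) allows us to replace $X_{j+1}$ by $X_j=z_j$ on the left sides. Both formulas follow.

Let $I_j$ be regular. By (\ref{dY}), (\ref{ereg}) and (\ref{delta}),
\begin{align*}
\Delta\delta_j-\Delta B_j&=E(I_j)-E(L_j)=O(\|R_j\|\,\|I_j\|^\nu),\\
\Delta(\kappa\delta)_j-\Delta A_j&=E(R_j)-E(I_j)=O(\|I_j\|^{1+\nu}).
\end{align*}
The first line and (\ref{kR}) allow us to replace $X_{j+1}$ by $\delta_{j+1}+z_j$. Since $X_j=\delta_j+z_j$, we get
\begin{align*}
\Delta(\kappa X)_j&\simeq\Delta(\kappa\delta)_j+z_j\Delta\kappa_j,\\
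\Delta(\kappa X^2)_j&\simeq\Delta(\kappa\delta^2)_j+2z_j\Delta(\kappa\delta)_j+z_j^2\Delta\kappa_j .
\end{align*}
The product rule for $(\kappa\delta)\cdot\delta$ gives $\Delta(\kappa\delta^2)_j\simeq\kappa_j\delta_j\Delta B_j+\delta_j\Delta A_j$. It remains to replace $\Delta(\kappa\delta)_j$ by $\Delta A_j$ and to use $\delta_j+2z_j=2X_j-\delta_j$.
\end{proof}

We can now define the monotone quantity. For a state $(l,r)$ put
\begin{align*}
\mathcal J&=\sum_{I=[a,b]\in\xi(l,r)}\Big(w(I)\big(\varphi(b)-\varphi(a)\big)+Y(I)\big(\varphi(a)+\varphi(b)\big)\Big),\\
\mathcal Q&=(y_{l+r}-y_l)(y_{l+r}-y_r-2y_l)-y_ly_r,\\
\mathcal F&=\mathcal J-sc^2-\mathcal Q .
\end{align*}
Put $\zeta=y_l$ for a right step and $\zeta=y_{l+r}-y_l$ for a left step. The \textbf{gain} of the step is
\begin{equation}\label{gain}
\gamma=\sum_{j<N}z_j^2(\kappa_j-\kappa_{j+1})+(\kappa_N-s')c'^2+2\zeta^2 .
\end{equation}
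By (\ref{mono}), all its terms are non-negative.

\begin{prop}\label{lyap}
For every step of block $n$ we have $\mathcal F'-\mathcal F=\gamma+O(\lambda^n)$.
\end{prop}
\begin{proof}
By (\ref{dY}) and (\ref{delta}), cutting $I_j$ changes $\mathcal J$ by
$$
\kappa_j\delta_j\Delta B_j-\delta_j\Delta A_j+B_j\Delta A_j-A_j\Delta B_j .
$$
Since $\Delta A_j\Delta B_j=O(\|I_j\|^2)$,
$$
B_j\Delta A_j-A_j\Delta B_j\simeq2X_j\Delta A_j-\Delta\big(A(B+2y_{l'})\big)_j .
$$
Sum over $j$ and use (\ref{id2}). As $\kappa_0X_0^2=sc^2$ for both types of step,
\begin{align*}
\mathcal J'-\mathcal J={}&\kappa_Nc'^2-sc^2+\sum_{j<N}z_j^2(\kappa_j-\kappa_{j+1})\\
&-A_N(B_N+2y_{l'})+A_0(B_0+2y_{l'})+O(\lambda^n).
\end{align*}
Substituting (\ref{ends}) and expanding, we find in both cases
$$
-A_N(B_N+2y_{l'})=\mathcal Q'+y_{l'}y_{r'},\qquad
A_0(B_0+2y_{l'})=2\zeta^2-\mathcal Q-y_{l'}y_{r'} .
$$
The proposition follows.
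\end{proof}

Let $\mathcal F_n$ be the value of $\mathcal F$ at the partition $\xi_n$, and let $G_n$ be the sum of the gains in block $n$. Since $a_{n+1}=O(n^2)$,
\begin{equation}\label{FG}
\mathcal F_{n+1}-\mathcal F_n=G_n+O(\lambda^n).
\end{equation}
We next show that $\mathcal F_n$ is at most quadratic in the quantities
$$
M_n=\max_{I\in\xi_n}|Y(I)|,\qquad P_n=\max_{I\in\xi_n}\dev(I).
$$

\begin{prop}\label{local}
For good $n$ we have $|\mathcal F_n|\le C(M_n+P_n+\lambda^n)^2$. Consequently $\sum_nG_n<\infty$.
\end{prop}
\begin{proof}
For an atom $I=[a,b]$,
$$
w(fI)Y(fI)-w(I)Y(I)=w(I)\big(\varphi(b)-\varphi(a)\big)+Y(fI)\big(\varphi(a)+\varphi(b)+E(I)\big).
$$
Sum this over $I\in\xi_n$. The left side telescopes along the two towers. On the right, use (\ref{dY}) and $\sum_I(\varphi(b)^2-\varphi(a)^2)=0$. With
$$
J_1=[x_l,0],\quad J_2=[0,x_r],\quad J_3=f^rJ_1=[x_{l+r},x_r],\quad J_4=f^lJ_2=[x_l,x_{l+r}],
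$$
we obtain
\begin{equation}\label{Jloc}
\mathcal J=\sum_{k=3,4}w(J_k)Y(J_k)-\sum_{k=1,2}w(J_k)Y(J_k)-\sum_{I\in\xi_n}Y(fI)E(I).
\end{equation}

Put $u=M_n+P_n+\lambda^n$. By (\ref{dY}), the numbers $Y(fI)$ and $Y(J_k)$ are $O(u)$. Hence so are $y_l$, $y_r$, $y_{l+r}$ and $c$. By (\ref{ereg}) and (\ref{esing}), $\sum_I|E(I)|=O(u)$.

Since $Y(J_1)+Y(J_2)=Y(J_3)+Y(J_4)$, only differences of the $w(J_k)$ matter in (\ref{Jloc}). Summing the definition of $E$ along the left tower gives
$$
w(J_3)-w(J_1)=y_{l+r}-y_l+y_r+\sum_{j<r}E(f^jJ_1)=O(u).
$$
In the same way $w(J_4)-w(J_2)=O(u)$.

Let block $n$ consist of right steps. Then $J_3$ is an end piece of $J_2$. As $n$ is good, $a_{n+1}$ is bounded. So $|J_3|/|J_2|$ and $|hJ_3|/|hJ_2|$ are bounded below, by Lemma \ref{geom}(a). Thus $|w(J_3)-w(J_2)|\le CP_n$ and $s\le C$. For left steps the same argument applies to $J_4\subset J_1$, and $s=0$. This proves the inequality.

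By (\ref{DK}) we have $M_n\le\Var\varphi$, and clearly $P_n\le1$. So $\mathcal F_n$ is bounded along good $n$, and (\ref{FG}) gives $\sum G_n<\infty$.
\end{proof}

\section{Estimates in terms of the gains}

We now bound $M_n$ and $P_n$ by the gains. Ratios of lengths within block $n$ can be exponentially large in $a_{n+1}$, so it is important that our estimates lose only powers of $a_{n+1}$.

Call a sequence $(u_n)$ \textbf{controlled} if, for some $C$ and $\lambda$,
$$
|u_n|\le C\,\hat a_n^{\,C}\Big(\lambda^n+\sum_{m\ge n_0}\lambda^{|m-n|}\sqrt{G_m}\Big).
$$
We have $a_{m+1}\le4\hat a_m$ and $\hat a_m\le(1+|m-n|)^2\hat a_n$. Therefore controlled sequences remain controlled under sums, shifts of the index, multiplication by $a_{n+1}$, and the operation $u_n\mapsto\sum_m\lambda^{|m-n|}|u_m|$. A quantity attached to states, steps or atoms is called controlled if its largest absolute value in block $n$ forms a controlled sequence. For example, $\sqrt\gamma$ and $\zeta$ are controlled.

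\begin{lemm}\label{base}
The quantities $y_l$, $y_r$ and $c$ are controlled.
\end{lemm}
\begin{proof}
\emph{The values $y_{q_n}$.} If block $n$ consists of right steps, then $y_{q_n}=y_l=\zeta$.

Let it consist of left steps, and consider its first state $(l,r)=(q_{n-1},q_n)$. There $s=0$. So the last step of block $n-1$ gives $\kappa c^2\le G_{n-1}$, where $\kappa$ belongs to the cut of $[x_l,x_r]$ at $x_{l+r}$.

The function $f^r(x)-x$ is convex on $[x_l,0]$. Its values at the endpoints are $x_{l+r}-x_l$ and $x_r$, and $x_r\le e^V(x_{l+r}-x_l)$ by (\ref{DK}). The arc $[x_l,x_r]$ is covered by $a_{n+1}+2$ arcs $[x,f^rx]$ with $x\in[x_l,0]$. Hence
$$
x_r-x_l\le Ca_{n+1}(x_{l+r}-x_l).
$$
The same holds for $g$, so $\kappa\ge1/(Ca_{n+1})$. Thus $c$ is controlled at this state, and so is $y_{q_n}=c+\zeta$.

\emph{Left blocks.} Here $y_r=y_{q_n}$, $c=y_r-\zeta$ and $y_{l'}=y_l+\zeta$. So all three quantities are controlled.

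\emph{Right blocks.} Sum (\ref{id1}) over $j<N$. By (\ref{ends}) we have $A_N-A_0=-c'$, and we obtain
$$
(1+s')c'-sc=\sum_{j<N}z_j\Delta\kappa_j-(\kappa_N-s')c'+O(\lambda^n).
$$
By (\ref{gain}) and the Cauchy--Schwarz inequality, the right side has absolute value at most $\sqrt{\gamma s}+C\lambda^n$. Number the states of the block by $i=0,\dots,a$, where $a=a_{n+1}$. Then $s_0\ge\dots\ge s_{a-1}>s_a=0$, and
\begin{equation}\label{rec}
(1+s_{i+1})c_{i+1}-s_ic_i=\varepsilon_i,\qquad|\varepsilon_i|\le(1+s_i)\varepsilon,
\end{equation}
with $\varepsilon=\sqrt{G_n}+C\lambda^n$.

Let $i_0$ be the first index with $s_{i_0}\le a$. Let $(c_i^*)$ be the solution of (\ref{rec}) with $c^*_{i_0}=0$. Then
\begin{align*}
|c_i^*|&\le(1+1/a)|c^*_{i+1}|+2\varepsilon&&\text{for }i<i_0,\\
(1+s_{i+1})|c^*_{i+1}|&\le(1+s_i)|c_i^*|+(1+a)\varepsilon&&\text{for }i_0\le i<a .
\end{align*}
Hence $|c_i^*|\le Ca^2\varepsilon$ for all $i$. The differences $c_i-c_i^*$ solve the homogeneous recursion, so they all have the same sign. Therefore, for $i<a$,
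$$
|c_i-c_i^*|\le\Big|\sum_{k<a}(c_k-c_k^*)\Big|\le|ay_{q_n}+y_{q_{n-1}}-y_{q_{n+1}}|+Ca^3\varepsilon .
$$
Thus $c$ is controlled. Finally $y_l=y_{q_n}$ and $y_{r'}=y_r+y_l-c$.
\end{proof}

\begin{lemm}\label{Mn}
The sequence $M_n$ and the quantities $X_j$ are controlled.
\end{lemm}
\begin{proof}
Sum (\ref{id1}) from $j$ to $N-1$ and use the Cauchy--Schwarz inequality. Since $A_N=y_{r'}-c'$, this gives
$$
\kappa_jB_j-A_j=-\kappa_jy_{l'}+\kappa_Nc'-y_{r'}+c'+O\big(\sqrt{\gamma\kappa_j}+\lambda^n\big).
$$
Divide by $1+\kappa_j$. By (\ref{mono}) and Lemma \ref{base}, the result is controlled. As $A_j+B_j=Y(I_j)$, we conclude that, up to controlled errors,
$$
Y(L_j)=\frac{\kappa_j}{1+\kappa_j}Y(I_j),\qquad Y(R_j)=\frac1{1+\kappa_j}Y(I_j).
$$
Follow a nested sequence of atoms through three blocks. All these factors are at most $1$. Lemma \ref{geom}(b) provides the same step for $f$ and for $g$, and at that step the factor is at most $C/(1+C)$. Hence $M_{n+3}\le\lambda M_n+u_n$ with $u_n$ controlled. It follows that $M_n$ is controlled, and then so are $A_j$, $B_j$ and $X_j$.
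\end{proof}

\begin{lemm}\label{L2}
The quantity $\big(\sum_{j<N}|I_j|(\pi_j-\tilde\pi_j)^2\big)^{1/2}$ is controlled.
\end{lemm}
\begin{proof}
For $\pi=e^{-\alpha}$, $\tilde\pi=e^{-\tilde\alpha}$ and $\delta=\tilde\alpha-\alpha$, we have $\pi-\tilde\pi=\omega\delta$, where
$$
\omega=\int_0^1e^{-(1-t)\alpha-t\tilde\alpha}dt\le1 .
$$
Differentiate $\mathcal K=\delta^{-1}\log\frac{1-\tilde\pi}{1-\pi}$ and apply Pinsker's inequality:
$$
-(1-\pi)\,\delta^2\,\frac{\partial\mathcal K}{\partial\alpha}
=\pi\log\frac{\pi}{\tilde\pi}+(1-\pi)\log\frac{1-\pi}{1-\tilde\pi}\ge2(\pi-\tilde\pi)^2 .
$$
Thus $-\partial_\alpha\mathcal K\ge2\omega^2/(1-\pi)$.

Let $I_j$ be regular. By (\ref{stand}) and (\ref{ereg}), there is a constant $c_1\in(0,1)$ with
$$
\Delta\alpha_j=\frac12\int_{R_j}\NN f\,dx+e_f(I_j)-e_f(L_j)\ge c_1|R_j|=c_1(1-\pi_j)|I_j| .
$$
Keep $\tilde\alpha=\tilde\alpha_j$ fixed and let $\alpha$ increase from $\alpha_j$ to $\alpha_j+c_1|R_j|$. In this range $1-\pi\le2(1-\pi_j)$ and $\omega\ge\omega_j/e$. Since $\mathcal K$ decreases in both variables, we get $\kappa_j-\kappa_{j+1}\ge c_1e^{-2}|I_j|\omega_j^2$. Now $\delta_j=X_j-z_j$, so
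$$
|I_j|(\pi_j-\tilde\pi_j)^2\le2|I_j|X_j^2+Cz_j^2(\kappa_j-\kappa_{j+1}).
$$
The singular atoms contribute $O(\lambda^n)$. The whole sum is therefore at most $2\max_jX_j^2+C\gamma+C\lambda^n$.
\end{proof}

\begin{lemm}\label{Pn}
The sequence $P_n$ is controlled.
\end{lemm}
\begin{proof}
\emph{An average bound.} For each state, interpolate $h^{-1}$ affinely on the $h$-images of the atoms. These interpolations converge uniformly to $h^{-1}$. One step changes the interpolation on $hI_j$ by at most $|I_j||\pi_j-\tilde\pi_j|$. So for $I\in\xi_n$,
$$
|I|\dev(I)\le\sum\ \max_{j<N,\ I_j\subset I}|I_j||\pi_j-\tilde\pi_j|,
$$
where the sum runs over all steps of all blocks $m\ge n$.

Fix a step of block $m$. As $I$ runs over $\xi_n$, the atoms which realize the maxima have total length at most $C\lambda^{m-n}$, by Lemma \ref{geom}(c). The Cauchy--Schwarz inequality and Lemma \ref{L2} now show that $\sum_{I\in\xi_n}|I|\dev(I)$ is controlled. By Lemma \ref{geom}(c) again, the minimum of $\dev$ over the long atoms of $\xi_n$ is controlled.

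\emph{Propagation along the long tower.} Let $I,fI,\dots,f^kI$ be long atoms. Put $F=Z_If^k$ and $\tilde F=Z_{hI}g^k$. These maps are uniformly bi-Lipschitz, and
$$
(Z_{f^kI}h)\circ F=\tilde F\circ Z_Ih .
$$
So each of $\dev(I)$ and $\dev(f^kI)$ is at most $C$ times the sum of the other and $\|F-\tilde F\|_{C^0}$.

Suppose that $I,\dots,f^{k-1}I$ are regular. By (\ref{ereg}), uniformly in $t\in(0,1)$,
$$
\log\frac{1-F(t)}{F(t)}=\log\frac{1-t}{t}+\frac12\sum_{i<k}\int_{f^iI}\NN f\,dx+O(\lambda^n).
$$
This is the M\"obius approximation of \cite{KV,CS13,BCD}. The same formula holds for $\tilde F$, and the two constant terms differ by $Y(f^kI)-Y(I)$. Hence $\|F-\tilde F\|_{C^0}\le C(M_n+\lambda^n)$.

Suppose that $k=1$ and $I$ is singular. Let $t$ and $\tilde t$ be the relative positions of the break $b_i$ in $I$ and of $h(b_i)$ in $hI$. Up to $O(\lambda^n)$, the maps $F$ and $\tilde F$ are piecewise affine, with one break of size $\sigma_i$ at $t$ and at $\tilde t$. So $\|F-\tilde F\|_{C^0}\le C(|t-\tilde t|+\lambda^n)$. Clearly $|t-\tilde t|\le\dev(I)$. Also $|t-\tilde t|\le C(\dev(fI)+\lambda^n)$, because
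$$
F(t)=\frac{t}{t+e^{-\sigma_i}(1-t)}+O(\lambda^n),
$$
and likewise for $\tilde F(\tilde t)$.

The long tower consists of at most $d$ singular atoms and at most $d+1$ runs of regular atoms. Hence $\dev$ is controlled on all long atoms. The short atoms are long at the next level.
\end{proof}

\section{Concentration at large partial quotients}

This section does not depend on Sections 5 and 6. We assume that $\Sigma>0$ and $\sigma_1,\sigma_2>0$.

Let $t_1,\dots,t_d\in\Ci$ be points, not necessarily distinct. For $\mu\in\mathcal P$, let $U_\mu$ be the continuous function of zero mean with
$$
U_\mu''=\sum_i\sigma_i\delta_{t_i}-\Sigma\mu .
$$
In the uniform norm, it depends continuously on $\mu$ and on the $t_i$. Write $U_v$ for $U_{\delta_v}$. We call $v\in\Ci$ a \textbf{peak} if $U_v$ attains its maximum only at $v$, and
\begin{equation}\label{peak}
|U_v'(v-)+U_v'(v+)|\le-\sum_{i:\,t_i=v}\sigma_i .
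\end{equation}

\begin{lemm}\label{two}
The points $t_i$ can be chosen so that there are two distinct peaks.
\end{lemm}
\begin{proof}
Suppose first that the indices can be divided into two groups in which the sizes have positive sums $\Sigma_1$ and $\Sigma_2$. Put $t_i=0$ on the first group and $t_i=1/2$ on the second. Let $v=\Sigma_1/(2\Sigma)$. The slopes of $U_v$ on $(0,v)$, $(v,1/2)$ and $(1/2,1)$ are $\Sigma/2$, $-\Sigma/2$ and $\Sigma_2-\Sigma/2$. The function $U_v$ is convex and non-constant on the circle cut at $v$. So $v$ is a peak, and by symmetry so is $-v$.

If there is no such division, then $\Sigma\le\min(\sigma_1,\sigma_2)$. Hence
$$
-\sum_{i\ge3}\sigma_i=\sigma_1+\sigma_2-\Sigma\ge\max(\sigma_1,\sigma_2).
$$
For small $\varepsilon>0$ put $t_1=-\varepsilon\sigma_2$, $t_2=\varepsilon\sigma_1$, and $t_i=0$ for $i\ge3$. The function $U_0$ has slope $\sigma_1$ on $(t_1,0)$, slope $-\sigma_2$ on $(0,t_2)$, and slope zero elsewhere. So $0$ is a peak. Up to a constant, $U_{1/2}(t)=U_0(t)+\frac\Sigma2\dist(t,0)$. So $1/2$ is a peak when $\varepsilon$ is small.
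\end{proof}

Fix such points $t_i$. Call a sequence of convergents $p/q$ of $\rho$ \textbf{admissible} if
$$
\theta:=p-q\rho>0,\qquad \varepsilon:=q\theta\to0,\qquad q\beta_i\to t_i\ \text{ in }\Ci\quad(1\le i\le d).
$$
For $m\in\mathcal P$ put $\chi_{q,v}(m)=\int\dist(qx,v)\,dm(x)$.

\begin{prop}\label{trap}
For every peak $v$ there is $\eta>0$ with the following property. Let $q$ run through an admissible sequence, and let $\beta_0\in\Ci$ satisfy $q\beta_0\to v$. For each $q$, let $m\in\mathcal P$ and $\tau\in[0,1]$ be such that the measure $m'=(1-\tau)m+\tau\delta_{\beta_0}$ satisfies
$$
m=\Phi(m'),\qquad\chi_{q,v}(m')\le\eta .
$$
Then $\chi_{q,v}(m)\to0$.
\end{prop}
\begin{proof}
Take a small open arc $\Omega\ni v$ which contains no $t_i\ne v$. Choose $\eta$ so small that $U_\mu$ attains its maximum only in $\Omega$ whenever $\int\dist(t,v)\,d\mu\le\eta$.

Let $\mu_q$ be the image of $m$ under $x\mapsto qx$. Passing to a subsequence, assume that $\mu_q\to\mu$ and $\tau\to\tau_*$. We must show that $\mu=\delta_v$.

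Put $\psi=\psi_{m'}$, whose variation is at most $V=\Sigma+\sum|\sigma_i|$. Put $u_q(t)=\sum_{qx=t}\psi(x)$, and let $\mathcal U_q$ be the primitive of $-u_q$ with zero mean. The measure $du_q$ is the image of $d\psi$ under $x\mapsto qx$. Therefore $\mathcal U_q$ converges uniformly to
$$
U:=U_{(1-\tau_*)\mu+\tau_*\delta_v}.
$$
Moreover, $u_q\to-U'$ at every point outside $\operatorname{supp}\mu\cup\{v,t_1,\dots,t_d\}$.

\emph{Step 1: $\mu$ is supported where $U$ is maximal.} Let $k$ be an integer with $0\le k\le1/\varepsilon$. For $0\le i<k$ and $0\le j<q$, the point $T^{iq+j}x$ lies in
$$
\big(x+jp/q-(i+1)\theta,\ x+jp/q-i\theta\big].
$$
These intervals are disjoint. Comparing $\psi$ with its average on each of them, we get
$$
\big|S_{kq}\psi(x)-\varepsilon^{-1}\big(\mathcal U_q(qx-k\varepsilon)-\mathcal U_q(qx)\big)\big|\le V .
$$
Since $m$ is $\psi$-conformal, $\int e^{S_{kq}\psi}dm=1$. Hence
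$$
\int\exp\frac{\mathcal U_q(t-k\varepsilon)-\mathcal U_q(t)}{\varepsilon}\,d\mu_q(t)\le e^V .
$$
Suppose that $U(t_*)<U(t^*)$. Choose $k$ with $k\varepsilon\to t_*-t^*$ in $\Ci$. Then the $\mu_q$-measure of a fixed neighbourhood of $t_*$ tends to zero. This proves the claim of Step 1.

If $\tau_*=1$, then $U=U_v$ and we are done. So let $\Sigma'=(1-\tau_*)\Sigma>0$. On $\Omega$ we have $U''\le-\Sigma'\mu$, because the right side of (\ref{peak}) is non-negative. Hence $U$ is maximal on a closed interval in $\Omega$, possibly a point, and $\mu$ is supported on its endpoints. Assume, for a contradiction, that $\mu\{z\}>0$ for some $z\ne v$.

\emph{Step 2: the slopes at $z$ are opposite.} Take a small arc $W=[t',t'']$ centred at $z$ which contains no other point of $\operatorname{supp}\mu\cup\{v,t_1,\dots,t_d\}$. Let $K=[x',x'']$ be a component of $\{x:qx\in W\}$. For large $q$, the arcs $T^jK$, $0\le j<q$, are disjoint and avoid $\beta_0,\dots,\beta_d$. On each of them $d\psi=(1-\tau)\Sigma\,dm$, and so
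$$
\log\frac{m(T^{j+1}K)}{m(T^jK)}=\frac{\psi(T^jx')+\psi(T^jx'')}2+O\big(m(T^jK)^2\big).
$$
The set $\Phi(\mathcal P)$ is compact and its elements have no point masses. So $\max_jm(T^jK)\to0$ uniformly in $K$, and the sum of the errors tends to zero. Further,
$$
|S_q\psi(x')-u_q(t')|\le\Sigma\,\mu_q[t'-\varepsilon,t']\to0,
$$
and likewise at $x''$. Thus, uniformly in $K$,
$$
\frac{m(T^qK)}{m(K)}\to\exp\Big(-\frac{U'(t')+U'(t'')}2\Big).
$$
Summing numerators and denominators over $K$ shows that $\mu_q(W-\varepsilon)/\mu_q(W)$ has the same limit. But both terms of this ratio tend to $\mu\{z\}>0$. Since $U$ is affine on each half of $W$, we obtain
\begin{equation}\label{balance}
U'(z-)+U'(z+)=0 .
\end{equation}

\emph{Step 3: the contradiction.} The derivative $U'$ jumps at $z$, so by (\ref{balance}) neither slope vanishes. Hence $z$ is the only maximum of $U$, and $\mu=\delta_z$. Suppose that $z>v$ in $\Omega$; the other case is symmetric. Then
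$$
U'=U_v'+\Sigma'\big(\mathbf 1_{(v,z)}-(z-v)\big).
$$
The jump of $U_v'$ at $v$ is $\sum_{t_i=v}\sigma_i-\Sigma$, so (\ref{peak}) gives $2U_v'(v+)\le-\Sigma$. Therefore
$$
U'(z-)+U'(z+)=2U_v'(v+)+\Sigma'-2\Sigma'(z-v)<0,
$$
which contradicts (\ref{balance}).
\end{proof}

\section{Proofs of main Theorems}

Conjugation by $x\mapsto-x$ replaces $\sigma$ by $-\sigma$ and $\rho$ by $1-\rho$. The continued fractions of $\rho$ and $1-\rho$ have the same tail, so our arithmetic conditions are preserved. We may therefore assume that $\Sigma>0$ in both theorems.

\medskip
\textbf{Proof of Theorem \ref{main1}.} The conclusions are not affected by smooth changes of coordinates. By Lemma \ref{convex}, we may assume (\ref{stand}). Proposition \ref{local}, Lemmas \ref{Mn} and \ref{Pn}, and the Cauchy--Schwarz inequality give
$$
|\mathcal F_n|\le C\Big(\lambda^n+\sum_m\lambda^{|m-n|}G_m\Big)\qquad\text{for good }n .
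$$
Since $\sum G_m<\infty$, this tends to zero along good $n$. Summing (\ref{FG}), we obtain
\begin{equation}\label{tail}
\sum_{m\ge n}G_m\le C\Big(\lambda^n+\sum_m\lambda^{|m-n|}G_m\Big)\qquad\text{for good }n .
\end{equation}

We show that (\ref{tail}) forces exponential decay. Let $k(m)$ be the number of good indices in $[n_0,m]$. For $K\in\mathbb N$ and $1<1+\varepsilon<\lambda^{-1/2}$, put
$$
W_m=(1+\varepsilon)^{\min(k(m),K)} .
$$
The difference $W_n-W_{n-1}$ vanishes unless $n$ is good, and it is at most $\varepsilon W_n$. Also $W_n\le(1+\varepsilon)^{|n-m|}W_m$. Multiply (\ref{tail}) by $W_n-W_{n-1}$ and sum over $n$:
$$
\sum_m(W_m-1)G_m\le C'\varepsilon\Big(1+\sum_mW_mG_m\Big),
$$
where $C'$ depends on neither $\varepsilon$ nor $K$. Fix $\varepsilon$ with $C'\varepsilon\le1/2$, and let $K\to\infty$. We get $\sum_m(1+\varepsilon)^{k(m)}G_m<\infty$. The good indices have positive lower density, so $G_m\le C\lambda^m$. Since $\hat a_n=O(n^2)$, every controlled sequence decays exponentially. In particular, $M_n\le C\lambda^n$.

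Define $\phi(x_j)=y_j$ on the forward orbit of $0$. Each atom of $\xi_m$ is a union of at most $a_{m+1}+1$ atoms of $\xi_{m+1}$. So the oscillation of $\phi$ on an atom of $\xi_n$ is at most
\begin{equation}\label{osc}
2\sum_{m\ge n}(a_{m+1}+1)M_{m+1}\le C\lambda^n .
\end{equation}
Thus $\phi$ extends continuously to the circle, and $\phi\circ f-\phi=\varphi$.

Both measures $e^{2\phi}dx$ and $E\mapsto|hE|$ satisfy $m(fE)=\int_E(Dg\circ h)\,dm$. By Lemma \ref{conf}, transported by $H_f$, they are proportional. Hence $Dh$ is a constant multiple of $e^{2\phi}$, and $h$ is a $C^1$ diffeomorphism. The estimate for $Z_{I^{(n)}}h$ follows from (\ref{osc}).

If $\rho$ has bounded type, then the atoms of $\xi_n$ have length at least $e^{-Cn}$, by Lemma \ref{geom}(a). In that case (\ref{osc}) shows that $\phi$ is H\"older continuous. \qed

\medskip
\textbf{Proof of Theorem \ref{main2}.} We may assume that $\sigma_1,\sigma_2>0$. Take the points $t_i$ and the two peaks $v^0,v^1$ from Lemma \ref{two}. Let $\eta$ be suitable for both peaks in Proposition \ref{trap}.

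The sign of $p_n-q_n\rho$ alternates, and $q_n\theta_n<1/a_{n+1}$. So there is an infinite sequence of convergents with $\theta=p-q\rho>0$ and $q\theta\to0$. By Weyl's theorem \cite{We}, for almost every $\beta$ the vectors $q\beta$ are equidistributed in $(\Ci)^d$ along this sequence. For such $\beta$, we extract an admissible sequence of denominators $Q_k$ with $Q_{k+1}\ge2^{k+2}Q_k$.

Fix a sequence $\mathbf v=(v_k)\in\{v^0,v^1\}^{\mathbb N}$, and write $\chi_k=\chi_{Q_k,v_k}$. Each component of $\{x:\dist(Q_kx,v_k)\le2^{-k}\}$ contains a component of the next such set. So there is a point $\beta_0$ with $\chi_k(\delta_{\beta_0})\le2^{-k}$ for all $k$.

By Proposition \ref{trap}, there are an index $k_0$ with $2^{-k_0}<\eta$ and numbers $\eta_k\le\eta$ tending to zero, with the following property. If $k\ge k_0$, $\tau\in[0,1]$ and $m'=(1-\tau)m+\tau\delta_{\beta_0}$, then
\begin{equation}\label{improve}
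m=\Phi(m')\ \text{ and }\ \chi_k(m')\le\eta\qquad\Longrightarrow\qquad\chi_k(m)\le\eta_k .
\end{equation}

We now use Schaefer's retraction argument \cite{Sc}. Fix $K\ge k_0$. For $m\in\mathcal P$, let $\tau(m)$ be the least $\tau\in[0,1]$ such that
$$
\chi_k\big((1-\tau)m+\tau\delta_{\beta_0}\big)\le\eta\qquad\text{for }k_0\le k\le K .
$$
The function $\tau$ is continuous, because $\chi_k(\delta_{\beta_0})<\eta$. By the Schauder--Tychonoff theorem, the map
$$
m\mapsto\Phi\big((1-\tau(m))m+\tau(m)\delta_{\beta_0}\big)
$$
has a fixed point $m$. By (\ref{improve}), $\chi_k(m)\le\eta_k\le\eta$ for $k_0\le k\le K$. Hence $\tau(m)=0$ and $m=\Phi(m)$. Let $K\to\infty$ and pass to a weak limit. We obtain a fixed point $m_{\mathbf v}$ of $\Phi$ with $\chi_k(m_{\mathbf v})\to0$. By Section 4, it defines a piecewise analytic map $f_{\mathbf v}\in\BB$.

Suppose that $\mathbf v$ and $\mathbf v'$ differ at infinitely many indices $k$. Along these indices, the sets
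$$
\big\{x:\dist(Q_kx,v_k)<\tfrac12\dist(v^0,v^1)\big\}
$$
have $m_{\mathbf v}$-measure tending to $1$ and $m_{\mathbf v'}$-measure tending to $0$. So the two measures are mutually singular. They are the pull-backs of Lebesgue measure by $H_{f_{\mathbf v}}$ and $H_{f_{\mathbf v'}}$. Hence the matching conjugacy between $f_{\mathbf v}$ and $f_{\mathbf v'}$ is singular. There is a continuum of sequences $\mathbf v$, any two of which differ infinitely often. This proves the first assertion.

Finally, a probability measure is singular with respect to all but countably many members of a family of mutually singular measures. Applying this to $E\mapsto|H_fE|$ proves the second assertion. \qed

\medskip
\textbf{Proof of Corollary \ref{main3}.} If no index satisfies $\sigma_i\Sigma>0$, then $\Sigma=0$ and \cite{BT} applies. If exactly one does, apply Theorem \ref{main1}.

In the remaining case, note that a $C^1$ conjugacy must send break points to break points. For almost every $\beta$, no non-trivial rotation preserves the set $\{\beta_1,\dots,\beta_d\}$. So the matching conjugacy is the only candidate, and Theorem \ref{main2} applies. \qed

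\medskip
\textbf{Afterthought.} Two questions remain open here. First, when at least two breaks have the sign of $\Sigma$, the rigid pairs $(\rho,\beta)$ form a null set. By \cite{GGY} one expects it to be non-empty for small breaks, and we have no description of it. Second, our proof of Theorem \ref{main1} uses the H\"older continuity of $\NN f$. For the maps of \cite{BCD}, with $\NN f\in L_p$, the natural conclusion for bounded type would be absolute continuity of $h$. The errors in Lemma \ref{floor} would then need a different treatment.

\end{document}
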